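\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\Esp}{\mathbb{E}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\trans}{\intercal}
\DeclareMathOperator{\im}{Im}

\title{Local search for Ramanujan coverings with any number of sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Hall, Puder and Sawin proved that every loopless graph of maximum degree $\Delta\ge2$ has, for every $r$, an $r$-sheeted covering whose new eigenvalues are at most $2\sqrt{\Delta-1}$. Their proof does not give an efficient way to find one.

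Polynomial-time algorithms are known for base graphs with two vertices and, since this year, for $r=2$. We treat all $r$ and all base graphs. We work with coverings in which some vertices are provisionally glued together, and we increase a weighted determinant by gluing and ungluing vertices.

For every $\Delta\ge5$, this local search finds the covering in deterministic polynomial time. In particular, every bipartite Ramanujan graph of degree at least five can be lifted efficiently to a Ramanujan graph with any prescribed number of sheets.

For degrees three and four we obtain a randomized quasi-polynomial algorithm. On irregular graphs, it also reaches the spectral radius of the universal cover up to an inverse polynomial error.
\end{abstract}

\section{Introduction}\label{sec:intro}

Ramanujan graphs are the regular graphs with asymptotically optimal spectral expansion. A connected $\Delta$-regular graph is Ramanujan if all its eigenvalues other than $\pm\Delta$ have absolute value at most $2\sqrt{\Delta-1}$. The first infinite families came from number theory \citep{LPS88,Mar88}. \citet{BL06} proposed to build them by taking coverings of a small graph. A covering inherits the spectrum of its base, so only its \emph{new} eigenvalues have to be controlled. Using interlacing families of polynomials, \citet{MSS15} showed that some 2-sheeted covering has all its new eigenvalues at most $2\sqrt{\Delta-1}$. \citet{MSS18} obtained the same bound for any number $r$ of sheets over a base with two vertices, and \citet{HPS18} proved it for every $r$ and every loopless base. On bipartite graphs the bound is automatically two-sided. In general it cannot be made two-sided \citep{Xu26a}.

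These proofs follow the largest root of an expected characteristic polynomial, which is hard to compute exactly. \citet{Coh16} gave a polynomial-time algorithm for the base with two vertices. For general bases, \citet{AOSS18} rounded interlacing families of depth $m$ in time $2^{\tilde O(m^{1/3})}$, and suggested that faster algorithms may exist. There has been much progress this year. \citet{JSS26} found good 2-sheeted coverings in expected polynomial time by a repair process, and \citet{Xu26b} gave a deterministic algorithm for bipartite bases. By iteration, these results apply whenever $r$ is a power of two. The polynomial-time algorithms for the Kadison--Singer problem \citep{EJ26,Kat26} lose a constant factor, which is too much here. The Ramanujan graphs constructed by \citet{OAI26} have a prescribed degree and size, but no prescribed base. To our knowledge, for a general base and a general $r$, no algorithm faster than that of \citet{AOSS18} was known.

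In this paper we give a deterministic polynomial-time algorithm for every $r$ and every $\Delta\ge5$ (Theorem~\ref{thm:main}). The strategy of repairing a partial solution is due to \citet{JSS26}, and we claim nothing new for $r=2$. For larger $r$, our partial solutions are coverings whose fibers are partitioned into blocks. The difficulty is that blocks can have any size, and that breaking up a large block disturbs its neighbors. We overcome it with an objective function that accounts for the parallel edges between blocks. This argument does not reach $\Delta\in\{3,4\}$, nor the sharper bound of \citet{HPS18} for irregular graphs. For these cases we prove a weaker result: a randomized algorithm that runs in quasi-polynomial time (Theorem~\ref{thm:quasi}).

Section~\ref{sec:model} defines partitioned coverings and the two moves between them. Section~\ref{sec:search} analyzes the local search. Section~\ref{sec:quasi}, which does not use Section~\ref{sec:search}, deals with the remaining cases.

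\section{A Partition Model for Unfinished Coverings}\label{sec:model}

\subsection{Coverings and new eigenvalues}

Throughout, $G=(V,E)$ is a multigraph without loops, with $n$ vertices and maximum degree at most $\Delta\ge2$, and $r\ge2$ is an integer. An \emph{$r$-covering} $H$ of $G$ has vertex set $V\times\{1,\dots,r\}$. The set $\{v\}\times\{1,\dots,r\}$ is the \emph{fiber} of $v$. Over each edge $e=uv$ of $G$, the graph $H$ has a perfect matching between the fibers of $u$ and $v$. We write $\nu_e(x)$ for the partner of $x$ in this matching.

Let $\Ncal$ be the space of real functions on the vertices of $H$ that sum to zero on each fiber. It is invariant under the adjacency matrix $A_H$. The \emph{new eigenvalues} of $H$ are those of $A_H$ on $\Ncal$, and $\lambda(H)$ denotes the largest one. The other eigenvalues of $H$ are those of $G$. If $G$ is bipartite, the new eigenvalues are symmetric about zero. We set
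\[
q=\Delta-1,\qquad z=2\sqrt q .
\]

\subsection{Partitioned coverings}

A \emph{state} $S=(H,\Pcal)$ consists of an $r$-covering $H$ and a partition $\Pcal$ of its vertices into \emph{blocks}, each contained in a fiber. Let $U(S)$ be the space of functions in $\Ncal$ that are constant on blocks, and let $M(S)$ be the orthogonal compression of $zI-A_H$ to $U(S)$. The state is \emph{feasible} if $M(S)$ is positive definite. We define
\begin{equation}\label{eq:D}
D(S)=\det M(S)\;\prod_{B\in\Pcal}\frac{|B|}{2^{|B|-1}} .
\end{equation}
If the blocks are the fibers, then $U(S)=\{0\}$, the determinant equals $1$, and $S$ is feasible for every $H$. If the blocks are singletons, feasibility means that $\lambda(H)<z$. We want to go from the first situation to the second through feasible states.

Fix a block $B$ of size $m\ge2$ in the fiber of a vertex $v$. It gives rise to two kinds of moves.

\paragraph{Merging.} Take an edge $e$ at $v$ and an unordered pair $\{x,y\}\subseteq B$ such that $\nu_e(x)$ and $\nu_e(y)$ lie in different blocks. Replace these two blocks by their union. We denote by $\Mcal$ the list of resulting states, with one entry for each admissible choice of $e$ and $\{x,y\}$.

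\paragraph{Splitting.} Fix $x_0\in B$. For each edge $e$ at $v$, choose $x_e\in B$ and exchange the partners of $x_0$ and $x_e$ over $e$. Then replace $B$ by $\{x_0\}$ and $B\setminus\{x_0\}$. We denote the resulting state by $S'$. Expectations refer to independent uniform choices of the $x_e$.

\medskip
The two moves are tied together by the following identity.

\begin{proposition}[Determinant identity]\label{prop:identity}
Let $S$ be feasible and $\gamma=m/(2(m-1))$. Every state in $\Mcal$ is feasible, and $S'$ is feasible if and only if $D(S')>0$. Moreover,
\begin{equation}\label{eq:identity}
z\,D(S)=\gamma\,\Esp D(S')+\binom m2^{-1}\sum_{S''\in\Mcal}D(S'').
\end{equation}
\end{proposition}

\begin{proof}
Let $P$ be the orthogonal projection onto $U(S)$, and define the quadratic form $\Gamma(f)=\langle Pf,M(S)^{-1}Pf\rangle$. We write $\delta_x$ and $\mathbf 1_C$ for indicator functions.

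Consider a merge of two blocks $C\ni\nu_e(x)$ and $C'\ni\nu_e(y)$. The space $U(S'')$ is the orthogonal complement in $U(S)$ of
\[
g=P\bigl(\delta_{\nu_e(x)}-\delta_{\nu_e(y)}\bigr)=\frac{\mathbf 1_C}{|C|}-\frac{\mathbf 1_{C'}}{|C'|}.
\]
Hence $S''$ is feasible, and Cramer's rule gives $\det M(S'')/\det M(S)=\Gamma(g)/\|g\|^2$. The product in \eqref{eq:D} is multiplied by $(|C|+|C'|)/(2|C||C'|)=\|g\|^2/2$. Therefore
\begin{equation}\label{eq:merge}
D(S'')/D(S)=\tfrac12\,\Gamma\bigl(\delta_{\nu_e(x)}-\delta_{\nu_e(y)}\bigr).
\end{equation}

Now consider a split, with new covering $H'$. Functions in $U(S)$ are constant on $B$, so the exchanges do not alter the compression of the adjacency matrix to $U(S)$. The space $U(S')$ is the orthogonal sum of $U(S)$ and the line spanned by the unit vector $u=\sqrt{m/(m-1)}\,(\delta_{x_0}-\mathbf 1_B/m)$. We have $\langle u,A_{H'}u\rangle=0$ because $G$ has no loops, and
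\[
A_{H'}u=\sum_{e\ni v}b_e,\qquad
b_e=\sqrt{\frac m{m-1}}\Bigl(\delta_{\nu_e(x_e)}-\frac1m\sum_{x\in B}\delta_{\nu_e(x)}\Bigr).
\]
The Schur complement of $M(S)$ in $M(S')$ is thus $z-\Gamma(\sum_eb_e)$. The product in \eqref{eq:D} is divided by $\gamma$, so that
\begin{equation}\label{eq:split}
\gamma\,D(S')/D(S)=z-\Gamma\Bigl(\sum_{e\ni v}b_e\Bigr).
\end{equation}
This proves the feasibility criterion. The $b_e$ are independent and centered, hence $\Esp\,\Gamma(\sum_eb_e)=\sum_e\Esp\,\Gamma(b_e)$. Writing a variance as a sum of squared differences gives
\[
\Esp\,\Gamma(b_e)=\binom m2^{-1}\sum_{\{x,y\}\subseteq B}\tfrac12\,\Gamma\bigl(\delta_{\nu_e(x)}-\delta_{\nu_e(y)}\bigr).
\]
A term vanishes when $\nu_e(x)$ and $\nu_e(y)$ share a block, and is given by \eqref{eq:merge} otherwise. Taking expectations in \eqref{eq:split} yields \eqref{eq:identity}.
\end{proof}

\section{Polynomial-Time Local Search}\label{sec:search}

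In this section $\Delta\ge5$, that is, $q\ge4$.

\subsection{Objective function}

Identity \eqref{eq:identity} says that the neighbors of a state cannot all have a small determinant. To turn it into an ascent method, we multiply $D$ by a combinatorial weight.

\paragraph{Bundles.} A \emph{bundle} is a nonempty set consisting of all the edges of $H$ that lie over one edge of $G$ and join two given blocks. It is \emph{thick} if it has at least two edges, in which case neither block is a singleton. The \emph{block graph} of $S$ has the non-singleton blocks as vertices and the thick bundles as edges. Let $c(S)$ be its number of connected components, and put
\[
k(S)=\sum_{B\in\Pcal}(|B|-1),\qquad T(S)=\sum_{\text{bundles }F}(|F|-1).
\]
Note that $0\le k(S)\le N$, where $N=n(r-1)$.

\paragraph{Weights.} We use the parameters
\[
\kappa=\frac q{q-1},\qquad \beta=1+\frac2{5q},\qquad L=25\,q\,r\,N^2,\qquad \psi(k)=L-k^2 .
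\]
They satisfy $1<\beta<\kappa\le4/3$ and $\beta^q\le e^{2/5}<3/2$. The weight and the objective function are
\begin{equation}\label{eq:J}
w(S)=\Bigl(\frac{\sqrt q}{\beta}\Bigr)^{k(S)}\beta^{T(S)}\Bigl(\frac\beta\kappa\Bigr)^{c(S)}\frac1{\psi(k(S))},
\qquad J(S)=D(S)\,w(S).
\end{equation}
We call a non-singleton block \emph{removable} if it is not a cut vertex of the block graph. Unless all blocks are singletons, a removable block exists: take an isolated vertex or a leaf of a spanning forest.

\begin{proposition}[Weight inequality]\label{prop:weight}
For the moves associated with a removable block $B$,
\begin{equation}\label{eq:weight}
\gamma\,\Esp\frac{w(S)}{w(S')}+\binom m2^{-1}\sum_{S''\in\Mcal}\frac{w(S)}{w(S'')}\le z\Bigl(1-\frac1L\Bigr).
\end{equation}
\end{proposition}

\begin{proof}
A merge increases $k$ by one. It fuses two bundles at $B$, so it increases $T$ by at least one. It does not increase $c$, since thick bundles stay thick and the merged block is joined to $B$ by a thick bundle. Apart from the factor involving $\psi$, the weight is therefore multiplied by at least $\sqrt q$.

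A split decreases $k$ by one. It decreases $T$ by the number $X$ of edges $e$ at $v$ for which the edge of $H$ at $x_e$ over $e$ lies in a thick bundle. Put $Y=c(S')-c(S)$ and
\[
s=\frac{\gamma q}\beta\,\Esp\bigl[\beta^X(\kappa/\beta)^Y\bigr],\qquad t=|\Mcal|\Big/\binom m2 .
\]
With $k=k(S)\ge1$, the left-hand side of \eqref{eq:weight} is at most
\begin{equation}\label{eq:st}
\frac{s\,\psi(k-1)+t\,\psi(k+1)}{\sqrt q\,\psi(k)} .
\end{equation}
We claim that one of the following holds:
\[
\text{(a)}\quad s\le q\ \text{ and }\ s+t\le2q;
\qquad\qquad
\text{(b)}\quad s+t\le2q-\frac1{4r}.
\]
This is enough. Under (a), since $\psi(k-1)\ge\psi(k+1)>0$, the numerator of \eqref{eq:st} is at most $q\psi(k-1)+q\psi(k+1)=2q(\psi(k)-1)$. Under (b), we use $\psi(k-1)\le\psi(k)+2N$ and $\psi(k)\ge24qrN$ to bound it by
\[
\Bigl(2q-\frac1{4r}\Bigr)\psi(k)+4qN\le2q(\psi(k)-1).
\]
In both cases \eqref{eq:weight} follows from $\psi(k)\le L$. We prove the claim in three cases.

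\medskip\noindent\emph{Case 1: $m=2$.} Here $\gamma=1$, and $B$ disappears from the block graph. Let $j$ be the number of thick bundles at $B$. Then $X=j$ and $t\le q+1-j$. If $j=0$, then $Y=-1$ and $s=q/\kappa=q-1$, so (a) holds. If $j\ge1$, then $Y=0$ because $B$ is removable. As $0\le j-1\le q$, convexity gives
\[
s=q\beta^{j-1}\le q+(j-1)(\beta^q-1)\le q+\frac{j-1}2 .
\]
So (a) holds for $j=1$ and (b) holds for $j\ge2$.

\medskip
When $m\ge3$, the block $B\setminus\{x_0\}$ remains in the block graph. Since $B$ is removable, $Y=1$ if $B$ has a thick bundle and $B\setminus\{x_0\}$ has none, and $Y=0$ otherwise. The event $Y=1$ is possible only if the thick bundles at $B$ all have size two and lie over distinct edges of $G$. In that situation let $j$ be their number, and in every other situation put $j=0$. If $j=0$, then $Y=0$. If $j\ge1$, the event $Y=1$ has probability $(2/m)^j$, and $X=j$ on it.

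\medskip\noindent\emph{Case 2: $m\ge3$ and $j=1$.} Here $X=Y$, so
\[
s=\frac{\gamma q}\beta\Bigl(1+\frac2m(\kappa-1)\Bigr)=\frac1\beta\Bigl(\frac q2+\frac{q/2+\kappa}{m-1}\Bigr),
\qquad t\le q+1-\frac2{m(m-1)} .
\]
Thus (a) follows from $s\le q-1+2/(m(m-1))$, which we now check.
\begin{itemize}
\item For $m\ge5$, we have $s\le5q/8+1/3\le q-1$.
\item For $m=4$, we have $s\le2q/3+4/9\le q-5/6$.
\item For $m=3$, we need $(3q/4+\kappa/2)/\beta\le q-2/3$. If $q=4$, both sides equal $10/3$. If $q=5$, the left-hand side is $875/216<13/3$. If $q\ge6$, it is at most $3q/4+3/5\le q-2/3$.
\end{itemize}

\noindent\emph{Case 3: $m\ge3$ and $j\ne1$.} Let $p=\Esp X/\Delta\in[0,1]$. A thick bundle of size $h$ contributes $h/m$ to $\Esp X$, and excludes $\binom h2\ge h/2$ pairs from $\Mcal$. Hence
\[
t\le(q+1)\Bigl(1-\frac p{m-1}\Bigr).
\]
By convexity, $\Esp\beta^X\le1-p+p\beta^{q+1}$. Since $q\beta^q\le2(q-1)$, we get
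\[
s\le(1-p)\frac{\gamma q}\beta+2p\gamma(q-1)+\tau,
\]
where $\tau$ accounts for the event $Y=1$. We have $\tau=0$ if $j=0$. If $j\ge2$, then
\[
\tau=\frac{\gamma q}\beta\Bigl(\frac{2\beta}m\Bigr)^j\Bigl(\frac\kappa\beta-1\Bigr)
\le\frac{2q(\kappa-\beta)}{m(m-1)}\le\frac{28}{15\,m(m-1)},
\]
because $2\beta\le m$ and $q(\kappa-\beta)=\kappa-2/5\le14/15$. Adding the bounds on $s$ and $t$, we obtain
\begin{equation}\label{eq:slack}
2q-s-t\ge(1-p)\,\sigma+\frac{2p}{m-1}-\tau,\qquad\text{where }\sigma=q-1-\frac{\gamma q}\beta .
\end{equation}
For $m\ge4$ we have $\sigma\ge q/3-1\ge1/(m-1)$ and $\tau\le1/(2(m-1))$. The right-hand side of \eqref{eq:slack} is then at least $1/(2(m-1))$.

For $m=3$ we have $\sigma=q/4-1+3q/(10q+4)$, which equals $3/11$ if $q=4$ and exceeds $1/2$ if $q\ge5$. If $j=0$, the right-hand side of \eqref{eq:slack} is at least $3/11$. If $j\ge2$, then $(1-p)\sigma+p\ge7/15$. This is clear for $q\ge5$, and for $q=4$ it follows from $p=2j/15\ge4/15$. Since $\tau\le14/45$, the right-hand side is at least $7/45$.

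As $r\ge m$, statement (b) holds in every subcase.
\end{proof}

\begin{corollary}[Existence of an ascent move]\label{cor:ascent}
Let $S$ be feasible, let $B$ be removable, and put $\theta=1+1/L$. Either $J(S'')>\theta J(S)$ for some $S''\in\Mcal$, or
\begin{equation}\label{eq:positive}
\Esp\Bigl[\frac{D(S')}{D(S)}-\theta\,\frac{w(S)}{w(S')}\Bigr]>0 .
\end{equation}
\end{corollary}

\begin{proof}
Suppose that $D(S'')/D(S)\le\theta\,w(S)/w(S'')$ for all $S''\in\Mcal$. By \eqref{eq:identity} and \eqref{eq:weight}, $\gamma$ times the expectation in \eqref{eq:positive} is at least $z-\theta z(1-1/L)>0$.
\end{proof}

\subsection{Construction algorithm}

\paragraph{Ascent scheme.} Start from any $r$-covering, with the fibers as blocks. As long as some block is not a singleton, choose a removable block and proceed as follows.
\begin{enumerate}
\item If some merge multiplies $J$ by more than $\theta$, perform it.
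\item Otherwise, perform a split for which the bracket in \eqref{eq:positive} is positive.
\end{enumerate}
When all blocks are singletons, return the covering.

\begin{theorem}[Polynomial-time construction]\label{thm:main}
Let $\Delta\ge5$ and $r\ge2$, and let $G$ be a loopless multigraph with $n$ vertices and maximum degree at most $\Delta$. The ascent scheme returns an $r$-covering $H$ of $G$ with
\[
\lambda(H)<2\sqrt{\Delta-1}.
\]
It can be run deterministically with a number of bit operations polynomial in $n$, $r$ and $\Delta$.
\end{theorem}

\begin{proof}
Corollary~\ref{cor:ascent} shows that a move is always available. The chosen split has $D(S')>0$, so all visited states are feasible by Proposition~\ref{prop:identity}. Each move multiplies $J$ by more than $1+1/L$.

The initial state has $J\ge2^{-N-n}/L$. In any feasible state, $M(S)$ has dimension at most $N$ and norm at most $2\Delta$, and $T(S)\le nr\Delta/2$. Hence $J\le(2\Delta)^N\Delta^N2^{nr}$. The scheme therefore stops after $O(L\,nr\log\Delta)$ moves. Its last state is feasible and has only singletons, so $\lambda(H)<z$.

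It remains to carry out one move. Let the columns of $R$ form a basis of $U(S)$, with integer entries bounded by $r$. Then
\[
\Gamma(f)=f^\trans R\bigl(R^\trans(zI-A_H)R\bigr)^{-1}R^\trans f
\]
is computed exactly by linear algebra over $\mathbb Q(\sqrt q)$. States are combinatorial objects, so bit lengths do not grow from one move to the next. There are at most $\Delta r^2$ merges, and we test them all using \eqref{eq:merge}.

To find the split, we fix the $x_e$ one at a time, keeping the conditional expectation in \eqref{eq:positive} positive. When the $x_e$ with $e\in I$ are fixed, the conditional expectation of $\Gamma(\sum_eb_e)$ is
\[
\Gamma\Bigl(\sum_{e\in I}b_e\Bigr)+\sum_{e\notin I}\Esp\,\Gamma(b_e),
\]
which handles the first term through \eqref{eq:split}. The second term is constant if $m=2$. If $m\ge3$, it is a known multiple of $\beta^X+(\kappa/\beta-1)\beta^XY$. Both $\beta^X$ and $\beta^XY$ are products of functions of the individual $x_e$, so their conditional expectations factorize.
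\end{proof}

\begin{corollary}[Ramanujan coverings]
Given a bipartite Ramanujan graph of degree at least five and any $r\ge2$, a Ramanujan $r$-covering can be constructed in deterministic time polynomial in its size.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:main} and symmetry, the new eigenvalues lie in $(-z,z)$. The others are eigenvalues of the base. In particular $\Delta$ is a simple eigenvalue, so the covering is connected.
\end{proof}

The restriction on $\Delta$ comes from Proposition~\ref{prop:weight}, where the bound for $m=3$ in Case~2 is tight at $\Delta=5$. We do not know whether another weight works for $\Delta=3$ or $4$.

\section{Small Degrees and Irregular Graphs}\label{sec:quasi}

For the remaining cases we go back to the interlacing argument and make it effective at inverse polynomial accuracy. We alternate two classical tools: analytic continuation in a zero-free region \citep{Bar16}, and the sharpening of a rough estimate by self-reducibility \citep{SJ89}. The auxiliary notation of Sections~2.2 and~3 is no longer in force.

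\subsection{Expected determinants}

Let $s_1,\dots,s_m$ be independent Bernoulli variables with rational means $p_j$. Let $P_j$ and $Q_j$ be rational positive semidefinite $d\times d$ matrices, of rank at most one and norm at most one. For a complex symmetric matrix $K$ and $0\le k\le m$, put
\[
\Phi_k(K)=\Esp\det\Bigl(K+\sum_{j\le k}(s_j-p_j)(P_j-Q_j)\Bigr).
\]
The function $f(y,y')=\Phi_{k-1}(K+yP_k+y'Q_k)$ is affine in each variable. Its mean under a law on $(y,y')$ thus depends only on the means of $y$, $y'$ and $yy'$. With $c_k=p_k(1-p_k)$, it follows that for every $\xi>0$,
\begin{equation}\label{eq:rec}
\Phi_k(K)=\tfrac12\bigl(\Phi_{k-1}(K_\xi^+)+\Phi_{k-1}(K_\xi^-)\bigr),
\qquad K_\xi^\pm=K\pm\Bigl(\xi P_k-\frac{c_k}\xi Q_k\Bigr).
\end{equation}
We use the free parameter $\xi$ to remove the cancellation in this sum. The nonvanishing statement below is a standard consequence of the work of \citet{LS81}, but the proof yields it at no extra cost.

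\begin{proposition}[Phase alignment]\label{prop:phase}
Let $\alpha>0$, $R=\lceil10m/\alpha\rceil$ and $\Xi=[1/R,R]\cap R^{-3}\mathbb Z$. If $\im K\succeq\alpha I$, then $\Phi_k(K)\ne0$ and, for $k\ge1$,
\[
\min_{\xi\in\Xi}\ \tfrac12\bigl(|\Phi_{k-1}(K_\xi^+)|+|\Phi_{k-1}(K_\xi^-)|\bigr)\le e^{1/m}\,|\Phi_k(K)| .
\]
\end{proposition}

\begin{proof}
We use induction on $k$, for all $\alpha$ at once. For $k=0$, a matrix with positive definite imaginary part is invertible. Let $k\ge1$. By induction, $f$ does not vanish when one variable is real and the other has imaginary part greater than $-\alpha$. Since $f$ is affine in each variable, both partial derivatives of $\log f$ on $\Rbb^2$ have modulus at most $1/\alpha$ and nonpositive imaginary part. For a continuous choice of the argument, the function
\[
\vartheta(\xi)=\arg f(\xi,-c_k/\xi)-\arg f(-\xi,c_k/\xi)
\]
therefore satisfies $-2\xi/\alpha\le\vartheta(\xi)\le2/(\xi\alpha)$. By continuity, $|\vartheta|\le2/(R\alpha)$ somewhere in $[1/R,R]$. On this interval $|\vartheta'|\le4R^2/\alpha$, so $|\vartheta(\xi)|\le6/(R\alpha)\le3/(5m)$ for some $\xi\in\Xi$. At that point, \eqref{eq:rec} gives
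\[
|\Phi_k(K)|\ge\cos\Bigl(\frac3{10m}\Bigr)\cdot\tfrac12\bigl(|\Phi_{k-1}(K_\xi^+)|+|\Phi_{k-1}(K_\xi^-)|\bigr)>0,
\]
and the cosine is at least $e^{-1/m}$.
\end{proof}

In particular, for real $K$, the monic polynomial $t\mapsto\Phi_k(K+tI)$ has only real roots.

\subsection{Estimation algorithm}

The running times in this subsection omit a factor polynomial in the bit length of the data.

\begin{proposition}[Evaluation near the real axis]\label{prop:eval}
Let $0<\alpha\le1/2$. Given $k$, a rational real symmetric $K$ and $t\in\mathbb Q(\ii)$ with $\im t\ge\alpha$, one can estimate $\log|\Phi_k(K+tI)|$ within $1/20$, with probability at least $3/4$, in time $(dm/\alpha)^{O(\log(dm/\alpha))}$.
\end{proposition}

\begin{proof}
For $a\ge\alpha$, let $\mathsf T(a,\delta)$ be the task of estimating this quantity within $\delta$, for arbitrary $k$, real $K$ and $\im t\ge a$.

\medskip\noindent\emph{Initialization.} Let $a\ge10m^2$. Use \eqref{eq:rec} with $\xi=1$, together with the derivative bound from the previous proof. This shows that $\log|\Phi_j|$ and $\log|\Phi_{j-1}|$ differ by at most $5/a$ at $K+tI$. Thus $\log|\det(K+tI)|$, computed within $1/(2m)$, solves $\mathsf T(a,1/m)$.

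\medskip\noindent\emph{Sharpening.} We reduce $\mathsf T(a,\delta)$ to $\mathsf T(a,1/m)$. Start from the matrix $K+tI$ and do the following for $j=k,\dots,1$. For each $\xi\in\Xi$, get estimates $V_\xi^\pm$, within a factor $e^{1/m}$, of $|\Phi_{j-1}|$ at the two successors of the current matrix in \eqref{eq:rec}. Choose $\xi$ minimizing $V_\xi^++V_\xi^-$, and move to one of the two successors with probability proportional to $V_\xi^\pm$. The imaginary part of the matrix never changes.

Let $\pi_j$ be the probability of the sign drawn at step $j$, and let $Z$ be the determinant of the final matrix divided by $\prod_j(2\pi_j)$. Identity \eqref{eq:rec} holds for all $\xi$, so $\Esp Z=\Phi_k(K+tI)$. By Proposition~\ref{prop:phase}, at each step,
\[
\frac{|\Phi_{j-1}(\text{next matrix})|}{2\pi_j\,|\Phi_j(\text{current matrix})|}\le e^{3/m}.
\]
Rounding the probabilities to dyadic rationals raises this bound to at most $e^{4/m}$. Hence $|Z|\le e^4|\Esp Z|$. By Hoeffding's inequality, the average of $O(\delta^{-2}\log(1/\zeta))$ independent runs solves $\mathsf T(a,\delta)$ with failure probability at most $\zeta$.

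\medskip\noindent\emph{Continuation.} We reduce $\mathsf T(a,1/m)$ to $\mathsf T(2a,\delta)$. Let $b=\im t$ and
\[
u(w)=\log\bigl|\Phi_k\bigl(K+(t+3\ii b+2bw)I\bigr)\bigr| .
\]
The polynomial has $d$ real roots, all at distance at least $4b$ from $t+3\ii b$. So for $|w|<2$,
\[
u(w)=\sum_{l\in\mathbb Z}u_l\,|w|^{|l|}e^{\ii l\arg w},\qquad |u_l|\le d\,2^{-|l|}\quad(l\ne0).
\]
We want $u(-3\ii/2)$. The values of $u$ on $|w|=1$ are instances of $\mathsf T(2a,\delta)$. (Irrational evaluation points are replaced by nearby rational ones, which is harmless since $u$ is $d$-Lipschitz on the unit disc.) The discrete Fourier transform on $4h$ equally spaced points recovers each $u_l$ with $|l|\le h$ within $\delta+4d\,8^{-h}$. The truncated series then gives $u(-3\ii/2)$ within
\[
6\,(3/2)^h\bigl(\delta+4d\,8^{-h}\bigr)+6d\,(3/4)^h .
\]
This is at most $1/(2m)$ for some $h=O(\log(2dm))$ and $\delta=(2dm)^{-O(1)}$, which leaves room for arithmetic errors.

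\medskip\noindent\emph{Recursion.} Alternating the two reductions, we reach the initialization after $O(\log(m/\alpha))$ levels. Take $\log(1/\zeta)$ to be a large constant times $dm/\alpha$. Each call then makes $(dm/\alpha)^{O(1)}$ further calls, on data of polynomial bit length, and this gives the stated running time. To bound the failure probability, consider the process in which every inaccurate answer is replaced by the exact one. In that process each sharpening fails with probability at most $\zeta$. By a union bound, it coincides with the actual algorithm with probability at least $3/4$.
\end{proof}

\begin{corollary}[Rounding]\label{cor:round}
Let $K$ be rational and real symmetric, and let $t^*$ be the largest root of $\Phi_m(K+tI)$. Let $0<\eta\le1/2$ with $\|K\|\le1/\eta$. In time $(dm/\eta)^{O(\log(dm/\eta))}$ one can find, with probability at least $2/3$, values $s_j\in\{0,1\}$ such that
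\[
K+\sum_{j\le m}(s_j-p_j)(P_j-Q_j)\succeq-(t^*+\eta)I .
\]
\end{corollary}

\begin{proof}
We fix $s_m,\dots,s_1$ in turn. At each stage, the conditional expectation of the determinant is a polynomial $g(t)=\Phi_k(K'+tI)$. Its roots $t_l$ are real and bounded in absolute value by $\|K\|+m$.

We first show how to locate its largest root. For real $x$,
\[
\log\Bigl|\frac{g(x+2\ii\alpha)}{g(x+\ii\alpha)}\Bigr|=\frac12\sum_l\log\Bigl(1+\frac{3\alpha^2}{(x-t_l)^2+\alpha^2}\Bigr).
\]
This exceeds $0.45$ if some root is within $\alpha$ of $x$, and is below $0.1$ if no root is within $4\alpha\sqrt d$. Using Proposition~\ref{prop:eval} and medians, we estimate it within $0.1$ on a grid of mesh $\alpha$. The largest grid point whose estimate exceeds $0.3$ is within $4\alpha\sqrt d$ of the largest root.

Now let $g_0$ and $g_1$ be the polynomials obtained by fixing the next variable. Their convex combinations correspond to other values of its mean, so they are all real-rooted. By the interlacing lemmas of \citet{MSS15}, one of $g_0,g_1$ therefore has largest root at most that of $g$. Keeping the one with the smaller estimate increases the largest root by at most $8\alpha\sqrt d$. We take $\alpha=\eta/(8md)$. After $m$ steps, the largest root is minus the smallest eigenvalue of the selected matrix.
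\end{proof}

\subsection{Application to coverings}

Let $\chi$ be the expected characteristic polynomial of $A_H$ on $\Ncal$, for a uniformly random $r$-covering $H$. \citet{HPS18} proved that $\chi$ is real-rooted and equals the average of the matching polynomials of the $(r-1)$-coverings of $G$. Let $\lambda^*\ge0$ be its largest root.

The roots of a matching polynomial are eigenvalues of path trees \citep{God81}. Here these trees are subtrees of the universal cover of $G$, of diameter at most $2nr-2$. Rooted at a leaf, such a tree embeds in the complete $(\Delta-1)$-ary tree of height $2nr-2$. Writing $\rho(G)$ for the spectral radius of the universal cover, we get
\begin{equation}\label{eq:lstar}
\lambda^*\le\rho(G),\qquad
\lambda^*\le2\sqrt{\Delta-1}\,\cos\frac\pi{2nr}\le2\sqrt{\Delta-1}-\frac2{(nr)^2}.
\end{equation}

\begin{theorem}[Quasi-polynomial construction]\label{thm:quasi}
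For every loopless multigraph $G$, every $r\ge2$ and every rational $0<\varepsilon<1$, a randomized algorithm finds an $r$-covering with $\lambda(H)\le\lambda^*+\varepsilon\le\rho(G)+\varepsilon$, with probability at least $2/3$, in time
\[
(nr\Delta/\varepsilon)^{O(\log(nr\Delta/\varepsilon))}.
\]
For $\varepsilon=(nr)^{-2}$, this covering satisfies $\lambda(H)<2\sqrt{\Delta-1}$.
\end{theorem}

\begin{proof}
As in \citet{MSS18} and \citet{HPS18}, we generate permutations by independent swaps. For $k=r,\dots,2$ and $i=1,\dots,k-1$, swap positions $i$ and $k$ with probability $1/(i+1)$. Round $k$ puts a uniformly chosen one of the first $k$ items in position $k$, so the result is uniform. The permutation matrix over an oriented edge $e=uv$ is thus $\pi_e=\sigma_{e,\ell}\cdots\sigma_{e,1}$, with $\ell=\binom r2$ and $\sigma_{e,j}=I-s_{e,j}a_ja_j^\trans$. Here each $a_j$ is a difference of two coordinate vectors, and the $s_{e,j}$ are independent Bernoulli variables.

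To make the dependence on the $s_{e,j}$ affine, we subdivide the edges. Take variables $x_v\in\Rbb^r$ for $v\in V$, and inner variables $x_{e,j}\in\Rbb^r$ for $0<j<\ell$. Put $x_{e,0}=x_u$ and $x_{e,\ell}=x_v$. For real $y$, let $W_s(y)$ be the matrix of the quadratic form
\[
\sum_{v}\Bigl((y-\deg v)\|x_v\|^2+\frac\Delta r\langle\mathbf 1,x_v\rangle^2\Bigr)
+\ell\sum_e\sum_{j=1}^\ell\|x_{e,j}-\sigma_{e,j}x_{e,j-1}\|^2 .
\]
Since $\sigma_{e,j}$ is orthogonal, this form is affine in $s$. The coefficient of $s_{e,j}$ is
\[
\frac\ell2\bigl(\langle a_j,x_{e,j}+x_{e,j-1}\rangle^2-\langle a_j,x_{e,j}-x_{e,j-1}\rangle^2\bigr).
\]
So $W_s(y)/(2\ell)$ has the form required in Corollary~\ref{cor:round}.

The block of $W_s(y)$ on the inner variables is orthogonally conjugate to a positive definite matrix that does not depend on $s$ or $y$. Minimizing over the inner variables of $e$ leaves $\|x_v-\pi_ex_u\|^2$. The Schur complement of this block is therefore $yI-A_H+\Delta\Pi$, where $\Pi$ is the projection onto $\Ncal^\perp$. Hence, for a constant $C>0$,
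\[
\Esp\det W_s(y)=C\,\chi(y)\det\bigl((y+\Delta)I-A_G\bigr),
\]
which is nonzero for $y>\lambda^*$.

The polynomial $t\mapsto\Esp\det(W_s(y)+tI)$ is monic and real-rooted. Its roots are negative for large $y$, because every $W_s(y)$ is then positive definite. They depend continuously on $y$ and cannot vanish while $y>\lambda^*$. So they are negative for all $y>\lambda^*$.

For rational $y\in(\lambda^*,\lambda^*+\varepsilon/2]$, Corollary~\ref{cor:round} now produces $s$ with $W_s(y)\succeq-\eta I$, where $\eta=\varepsilon/(2+2\ell\Delta)$. Let $H$ be the corresponding covering. Take a unit eigenvector in $\Ncal$ for $\lambda(H)$, and extend it by the minimizing inner variables. Each of these is a convex combination of orthogonal images of $x_u$ and $x_v$, so the extension has squared norm at most $1+\ell\Delta$. This gives $y-\lambda(H)\ge-\varepsilon/2$, and so $\lambda(H)\le\lambda^*+\varepsilon$.

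Since $\lambda^*\in[0,\Delta]$ is unknown, we try every positive multiple $y$ of $\varepsilon/2$ up to $\Delta+\varepsilon$, and keep the covering with the smallest $\lambda(H)$. The last assertion follows from \eqref{eq:lstar}.
\end{proof}

\end{document}
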